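\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Abn}{\mathrm{Abn}}
\newcommand{\Am}{\mathrm{Abn}^{\min}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\begin{center}
{\LARGE\bf A Sharp Sard Theorem for Singular Minimizers\\[2mm]
on Rank-Varying Sub-Riemannian Manifolds}\\[6mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{quotation}\noindent{\bf\em Abstract ---}
We determine how large the set of endpoints of the singular length minimizers issuing from a point can be, for smooth sub-Riemannian structures of corank at most one in dimension $n$ and for all smooth rank-varying structures in dimension $n=3$. No genericity or analyticity is assumed. The main result is that this set has zero $(n-\frac32)$-dimensional Hausdorff measure. In particular, the strong Sard conjecture on Martinet surfaces is true for minimizers. The exponent is optimal: for every $n\ge3$ we construct a corank-one structure and an almost-Riemannian structure for which the set has dimension exactly $n-\frac32$. In the same examples, singular curves that are only locally minimizing fill an open piece of a hypersurface. In corank two we prove that the set has zero $(n-\frac12)$-dimensional measure.
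\end{quotation}

\noindent{\bf MSC-class:} 53C17, 49K15, 58K05, 28A78

\section{Introduction}

Let $M$ be a smooth connected manifold of dimension $n$, and let $X_1,\dots,X_m$ be smooth vector fields whose iterated Lie brackets span every tangent space. The least time needed to steer the system
\begin{equation}\label{e-sys}
\dot q=u_1X_1(q)+\dots+u_mX_m(q),\qquad u_1^2+\dots+u_m^2\le1,
\end{equation}
from one point to another is a distance $d$ on $M$. The dimension of $\Delta(q)=\mathrm{span}\{X_i(q)\}$ is allowed to depend on $q$. Such \emph{rank-varying sub-Riemannian structures}, and among them the \emph{almost-Riemannian} ones, were studied by Agrachev, Boscain and Sigalotti in \cite{ABS}.

The theory of almost-Riemannian surfaces developed in \cite{ABS,ABCGS} relies on the fact that, in dimension two, every geodesic comes from the Hamiltonian flow. From dimension three on this is false \cite{Mon}. A minimizer may be \emph{singular}, that is, a critical point of the map sending a control to the endpoint of its trajectory. At the endpoint of such a curve the distance from the initial point may fail to be Lipschitz. A basic question of the theory is therefore how many points are reached in this way \cite[Problem III]{Ag14}.

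Fix $q_0\in M$. Denote by $\Abn(q_0)$ the set of endpoints of singular curves from $q_0$, and by $\Am(q_0)$ the set of endpoints of singular minimizers. The Sard conjecture and the minimizing Sard conjecture \cite{RT} state that these two sets, respectively, have zero volume. For a plane field on a three-manifold, nonconstant singular curves lie in the Martinet surface, and zero volume is automatic. The conjecture then takes a \emph{strong} form: the two-dimensional Hausdorff measure should vanish. This was proved by Zelenko and Zhitomirskii for generic distributions \cite{ZZ}, by Belotto da Silva and Rifford when the Martinet surface is smooth \cite{BR}, and by Belotto da Silva, Figalli, Parusi\'nski and Rifford in the analytic case \cite{BFPR}. In the generic and analytic cases the dimension of $\Abn(q_0)$ is at most one.

For general smooth structures the picture changed in 2026. Lerario, Rizzi and Tiberio \cite{LRT} found a distribution on $\R^4$ with $\Abn(q_0)=\R^4$, and Wang and Zelenko \cite{WZ} gave an equiregular example. If one keeps a single vertical coordinate in the construction of \cite{LRT}, one sees at once that the strong form fails as well for arbitrary singular curves; we claim no credit for this. The question that matters for the distance is the one about minimizers. There it is known that $\Am(q_0)$ is nowhere dense \cite{Ag09}, and Rifford \cite{Rif} proved that it has zero volume for complete structures of corank two and for generic distributions. In corank one, the Goh condition and the Sard--Federer theorem bound its dimension by $n-1$. To our knowledge no better bound was available for general smooth structures. In particular the strong form for minimizers was open in dimension three.

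Our goal is to find the exact answer in corank one and in dimension three. We prove that if $\dim\Delta(q)\ge n-1$ everywhere, or if $n=3$, then
\begin{equation}\label{e-main}
\Hh^{\,n-3/2}\big(\Am(q_0)\big)=0 ,
\end{equation}
where $\Hh^s$ denotes the Hausdorff measure of any auxiliary Riemannian metric. The same holds for generic almost-Riemannian structures of any dimension. If $\dim\Delta(q)\ge n-2$ everywhere, we prove that $\Hh^{n-1/2}(\Am(q_0))=0$, which strengthens the corank-two theorem of \cite{Rif}.

The generic and analytic results in dimension three suggest that the right exponent should be the integer $n-2$. It is not. For every $n\ge3$ we construct structures for which $\Am(q_0)$ has dimension exactly $n-\frac32$. The examples also show that minimality cannot be weakened to local minimality. Their smooth singular \emph{geodesics} fill an open subset of a hypersurface, so that for $n=3$ the strong Sard conjecture fails even for geodesics.

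The half-integer has a simple origin. Near the endpoint of a singular minimizer which is not normal, the distance decreases like a square root in a cone of directions. Since the distance is bounded, the square roots of the gaps between such endpoints are summable, and this costs half a dimension. The remaining dimension is lost because the endpoints lie on countably many hypersurfaces. In the examples a curve chooses, at each of infinitely many places, between a short and a long singular arc. The difference of length is slightly larger than the square root of the difference of height. The main difficulty is to show that \emph{every} sequence of choices gives a global minimizer.

Several ingredients come from earlier work. The notion of Goh rank is taken from \cite{Rif}, and second order openness with estimates was used in \cite{AL}. Summability of square roots of gaps is the classical condition on critical values in the line \cite{BN}. The chain of bumps, which realizes Kupka's counterexample to Sard's theorem, is that of \cite{LRT}. The use of a squared potential to prove minimality goes back to \cite{LS} and was developed in \cite{CJM}. Branching abnormal minimizers were constructed in \cite{RSS,RST}.

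Section~\ref{s-def} contains the definitions and the standard facts that we use. Section~\ref{s-loci} deals with the singular loci of the structure and with singular curves that are normal. In Section~\ref{s-drop} we establish the square root estimate and its measure-theoretic consequence. The main results are stated and proved in Section~\ref{s-main}, which ends with the construction of the examples.

\section{Rank-varying structures and singular curves}\label{s-def}

Throughout the paper smooth means $C^\infty$, hypersurfaces are smooth and embedded, and $n\ge3$.

A rank-varying sub-Riemannian structure is given by a Euclidean vector bundle over $M$ and a morphism to $TM$ whose image is bracket generating \cite{ABS,ABCGS}. It is almost-Riemannian if the bundle has rank $n$ and the morphism is invertible on a dense set. One can make the bundle trivial by adding a complement which is mapped to zero. This changes neither the distance nor the singular curves. We therefore work with a global family $X_1,\dots,X_m$ as in \eqref{e-sys}, and set
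\[
\Delta(q)=\mathrm{span}\{X_i(q)\},\qquad \Delta_2(q)=\mathrm{span}\{X_i(q),[X_i,X_j](q)\}.
\]

Fix $q_0\in M$. For $u$ in an open subset of $L^2([0,1],\R^m)$, the solution $\gamma_u$ of $\dot q=\sum u_iX_i(q)$, $q(0)=q_0$, is defined on $[0,1]$. The \emph{endpoint map} $E(u)=\gamma_u(1)$ is smooth. With $J(u)=\|u\|_{L^2}$, the distance $d(q_0,q)$ is the infimum of $J$ on $E^{-1}(q)$.

\begin{definition}
A control $u$ is \emph{singular} if $d_uE$ is not onto. It is a \emph{minimizer} if $J(u)=d(q_0,E(u))$. The set of endpoints of singular minimizers is $\Am(q_0)$. A \emph{geodesic} is an admissible curve whose sufficiently short arcs are minimizing.
\end{definition}

\subsection{Normal, abnormal and Goh lifts}

Let $h_i(\lambda)=\langle\lambda,X_i\rangle$, a function on $T^*M$ with Hamiltonian vector field $\vec h_i$. A \emph{lift} of $u$ is a solution of $\dot\lambda=\sum u_i\vec h_i(\lambda)$ which projects onto $\gamma_u$. The equation is linear in the fibres, so the lifts form a vector space, and a nonzero lift never vanishes.

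\begin{definition}
A lift is \emph{normal} if $h_i(\lambda(t))=u_i(t)$ for all $i$. It is \emph{abnormal} if it annihilates $\Delta(\gamma_u(t))$ for all $t$, and it is a \emph{Goh lift} if it annihilates $\Delta_2(\gamma_u(t))$ for all $t$. The \emph{Goh rank} of $u$ is the dimension of its space of Goh lifts. A control is \emph{normal} if it has a normal lift. A singular control which is not normal is \emph{strictly singular}.
\end{definition}

We use the following standard facts; see \cite[Chapters 8 and 12]{ABB} and \cite[Chapter 20]{AS}.

\begin{proposition}\label{p-std}\hfill
\begin{itemize}
\item[(a)] The map $\mu\mapsto\mu(1)$ identifies the abnormal lifts of $u$ with the annihilator of the image of $d_uE$.
\item[(b)] A control $u\ne0$ is normal if and only if $d_uJ$ vanishes on $\ker d_uE$. Normal lifts are the trajectories of the Hamiltonian $\frac12\sum h_i^2$. Hence normal controls form a smooth family $u^p$, indexed by the initial covector $p$ in an open subset of $T^*_{q_0}M$.
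\item[(c)] A strictly singular minimizer has Goh rank at least one.
\item[(d)] If $\mu$ is an abnormal lift of a minimizer $u$ and is not a Goh lift, then the quadratic form $\mu(1)\,d^2_uE$ on $\ker d_uE$ has infinite positive and negative indices.
\item[(e)] Let $Q$ be a continuous quadratic map from a Hilbert space to $\R^k$. If $\lambda Q$ has infinite negative index for every linear form $\lambda\ne0$, then there is $v_0$ such that $Q(v_0)=0$ and $d_{v_0}Q$ is onto.
\end{itemize}
\end{proposition}

We write $\exp(p)=E(u^p)$. We also need the Sard--Federer theorem \cite[3.4.3]{Fed}: a smooth map between finite-dimensional manifolds sends the set where its rank is at most $r$ to a set of Hausdorff dimension at most $r$.

\subsection{An example: Martinet-type structures}\label{ss-martinet}

Let $A(x,y)$ be smooth, and consider on $\R^3$ the orthonormal frame
\begin{equation}\label{e-XY}
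X=\partial_x+A\,\partial_z,\qquad Y=\partial_y .
\end{equation}
Since $[Y,X]=\partial_yA\,\partial_z$, the Martinet surface is $\{\partial_yA=0\}$. Every admissible curve contained in it is singular, with abnormal lift $dz-A\,dx$. Indeed, the equations for a lift are $\dot p_x=-u_1p_z\partial_xA$, $\dot p_y=-u_1p_z\partial_yA$, $\dot p_z=0$, and $(-A,0,1)$ solves them where $\partial_yA=0$. The same covector remains an abnormal lift if we add to the frame a vector field which vanishes along the curve, with zero control.

For $A=y^2$ the set $\Am(0)$ is the $x$-axis. The examples of Section~\ref{ss-constr} are of the form \eqref{e-XY}, with $A$ a small perturbation of $y^4$.

\section{Singular loci and normal singular curves}\label{s-loci}

Call a subset of a manifold \emph{thin} if it is contained in countably many hypersurfaces. The set of points where a smooth function vanishes without being flat is thin. Indeed, at each such point some partial derivative of the function vanishes and has nonzero differential.

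The next lemma is classical; compare \cite{Der} and \cite[Section 2]{BR}.

\begin{lemma}\label{l-char}
If $S\subset M$ is a hypersurface, its characteristic set $\{q\in S\mid\Delta(q)\subset T_qS\}$ is thin in $S$. In particular it has Hausdorff dimension at most $n-2$.
\end{lemma}

\begin{proof}
Write locally $S=\{x_n=0\}$. The vector fields $V$ such that $(Vx_n)|_S$ is flat at a given point $q\in S$ form a Lie algebra, and they are tangent to $S$ at $q$. This algebra cannot contain all the $X_i$. Hence every characteristic point is a non-flat zero of one of the functions $(X_ix_n)|_S$.
\end{proof}

\begin{lemma}\label{l-sigma}
The set
\[
\Sigma=\{q\mid \Delta_2(q)=\Delta(q)\neq T_qM\}\cup\{q\mid\dim\Delta(q)=1\}
\]
is thin in $M$.
\end{lemma}

\begin{proof}
Let $q\in\Sigma$ and $r=\dim\Delta(q)$, so that $1\le r<n$. Relabel the fields so that $X_1,\dots,X_r$ are independent at $q$. Consider the multivectors
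\[
X_1\wedge\dots\wedge X_r\wedge X_j\quad(j\le m),\qquad X_1\wedge\dots\wedge X_r\wedge[X_a,X_b]\quad(a,b\le r).
\]
They all vanish at $q$. Let $\mathcal M$ be the module of germs at $q$ generated by $X_1,\dots,X_r$ and by the flat vector fields. If all these multivectors were flat at $q$, then $\mathcal M$ would be a Lie algebra containing every $X_j$. This is impossible, since its values at $q$ span only $\Delta(q)$. So, in a chart, each point of $\Sigma$ is a non-flat zero of one of finitely many functions.
\end{proof}

\begin{lemma}\label{l-line}
The endpoints of the admissible curves from $q_0$ along which $\dim\Delta=1$ lie on countably many smooth arcs.
\end{lemma}

\begin{proof}
Cover $M$ by countably many flow boxes $U_a$, each for one of the $X_i$. Call the integral curves of that field in $U_a$ plaques. An admissible arc in $U_a$ along which $\dim\Delta=1$ lies in one plaque.

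Let $\gamma$ be a nonconstant curve as in the statement, reparametrized so as to be constant on no interval. Cut it into finitely many arcs, lying in plaques $\Pi_1,\dots,\Pi_k$ of boxes $U_{a_1},\dots,U_{a_k}$. The plaque $\Pi_1$ is determined by $a_1$. Near the $j$-th cut the curve lies in both boxes, so $\Pi_j\cap\Pi_{j+1}$ contains a nontrivial interval of $\Pi_j$. Distinct plaques of $U_{a_{j+1}}$ are disjoint. Hence there are countably many possibilities for $\Pi_{j+1}$ once $\Pi_j$ and $a_{j+1}$ are given. Thus $\Pi_k$ belongs to a countable family.
\end{proof}

\begin{proposition}\label{p-normal}
The endpoints of the controls which are both normal and singular form a set of Hausdorff dimension at most $n-2$.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the set of $p$ such that $u^p$ is singular. For $p\in\mathcal A$, let $\mu$ be a nonzero abnormal lift of $u^p$. Then $\mu(1)$ annihilates the image of $d_p\exp$, whose rank is therefore at most $n-1$. Adding a multiple of $\mu$ to a normal lift gives another normal lift of the same control. Hence
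\begin{equation}\label{e-line}
u^{p+s\mu(0)}=u^p\qquad\text{for all }s\in\R .
\end{equation}

The points of $\mathcal A$ where the rank is at most $n-2$ are handled by the Sard--Federer theorem. Let $p\in\mathcal A$ be a point of rank $n-1$. Choose a small neighbourhood $O$ of $p$ in an affine hyperplane transversal to $\ker d_p\exp$, so that $\exp$ embeds $O$ onto a hypersurface $S$.

Let $p'\in\mathcal A$ be close to $p$, with nonzero abnormal lift $\mu'$. The rank at $p'$ is $n-1$, and by \eqref{e-line} the kernel of $d_{p'}\exp$ is $\R\mu'(0)$. This line is close to $\ker d_p\exp$, so $p'+\R\mu'(0)$ meets $O$ at some point $p''$. Since $u^{p''}=u^{p'}$, the point $q=\exp(p')$ lies on $S$, and $\mu'(1)$ annihilates $T_qS$. Therefore $T_qS=\ker\mu'(1)\supset\Delta(q)$.

So $\exp$ maps a neighbourhood of $p$ in $\mathcal A$ into the characteristic set of $S$. Countably many such neighbourhoods cover the points of rank $n-1$, and Lemma~\ref{l-char} concludes the proof.
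\end{proof}

\section{The distance near the endpoint of a singular minimizer}\label{s-drop}

\subsection{A square root estimate}

\begin{lemma}\label{l-drop}
Let $u$ be a strictly singular minimizer whose Goh lifts are the multiples of $\mu\neq0$. Fix a chart around $q=E(u)$, and a vector $e$ with $\langle\mu(1),e\rangle\ne0$. Then there exist $c,r>0$ and an open cone $\Gamma$, containing $e$ or $-e$, such that
\begin{equation}\label{e-drop}
d(q_0,q')\le d(q_0,q)-c\,|q'-q|^{1/2}\qquad\text{if }q'-q\in\Gamma,\ |q'-q|<r .
\end{equation}
\end{lemma}

\begin{proof}
Take affine coordinates $(x,z)\in\R^{n-1}\times\R$ centred at $q$, with $e=(0,1)$ and $\ker\mu(1)=\{z=0\}$. Write $E=(E_x,E_z)$, so that $d_uE_z=0$, and set $F=(J-J(u),E_x)$. We first construct a continuous map $\Theta(t,x)$, defined near the origin, such that
\begin{equation}\label{e-theta}
F(\Theta(t,x))=(-t,x),\qquad \|\Theta(t,x)-u\|\le C\big(|t|+|x|^{1/2}\big).
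\end{equation}

Since $u$ is not normal, a linear form annihilating the image of $d_uF$ does not involve the component $J$. It is thus the final value of an abnormal lift, and it vanishes on $e$. If it is nonzero, this lift is not a Goh lift. After a linear change of coordinates we may write $F=(F',F'')\in\R^{n-k}\times\R^k$, where $d_uF'$ is onto, $d_uF''=0$, and $F''$ is a linear function of $E_x$. If $k=0$, then \eqref{e-theta} follows from the implicit function theorem.

Let $k\ge1$, and set $V=\ker d_uF$. This is a hyperplane in $\ker d_uE$. By Proposition~\ref{p-std}(d),(e), the map $Q=\frac12d_u^2F''|_V$ has a zero $v_0$ at which $d_{v_0}Q$ is onto. Choose a linear map $\iota:\R^k\to V$ such that $d_{v_0}Q\circ\iota$ is invertible. Let $\Psi(a,v)$, with $(a,v)\in\R^{n-k}\times V$, be a local parametrization of the space of controls such that
\[
\Psi(0,0)=u,\qquad F'(\Psi(a,v))=a,\qquad d_0\Psi(0,v)=v .
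\]
The map $F''\circ\Psi$ vanishes at the origin together with its differential. Therefore
\[
g(\eps,\alpha,\xi)=\eps^{-2}F''\big(\Psi(\eps\alpha,\eps(v_0+\iota\xi))\big)
\]
extends smoothly to $\eps=0$, and $g(0,0,\xi)=Q(v_0+\iota\xi)$. By the implicit function theorem, the equation $g=\beta$ has a smooth solution $\xi(\eps,\alpha,\beta)$ near the origin.

Given a small $(a,b)\neq0$ in $\R^{n-k}\times\R^k$, put $\eps=C_0(|a|+|b|^{1/2})$, with $C_0$ a large constant, and $\xi=\xi(\eps,a/\eps,b/\eps^2)$. The control $\Psi(a,\eps(v_0+\iota\xi))$ is mapped by $F$ to $(a,b)$. It depends continuously on $(a,b)$ and is at distance $O(\eps)$ from $u$. Since $b$ depends only on $x$, this proves \eqref{e-theta}.

Now let $\zeta(t,x)=E_z(\Theta(t,x))$. This function is continuous. Since $d_uE_z=0$,
\[
|\zeta(t,x)|\le C_1(t^2+|x|).
\]
Fix a small $t_0>0$. Then $\zeta(t_0,0)\ne0$, for otherwise $\Theta(t_0,0)$ would reach $q$ with cost $J(u)-t_0$. Replacing $z$ by $-z$ if necessary, assume that $\zeta(t_0,0)>0$. Let $\Gamma=\{z>2C_1|x|\}$. For small $(x,z)\in\Gamma$ we have $\zeta(0,x)<z<\zeta(t_0,x)$, so $\zeta(t,x)=z$ for some $t\in(0,t_0)$. Then $z\le C_1t^2+z/2$. The control $\Theta(t,x)$ reaches $(x,z)$, and its cost is
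\[
J(u)-t\le d(q_0,q)-\sqrt{z/(2C_1)}.
\]
On $\Gamma$ the coordinate $z$ is comparable with $|q'-q|$, and \eqref{e-drop} follows.
\end{proof}

\subsection{A lemma on Hausdorff measures}

\begin{lemma}\label{l-meas}
Let $F\subset\R^k$ and let $\varrho:F\to\R$ be any function. Assume that for every $q\in F$ there exist $c,r>0$ and a nonempty open cone $\Gamma$ such that
\[
\varrho(q')\le\varrho(q)-c\,|q'-q|^{1/2}\qquad\text{if }q'\in F,\ q'-q\in\Gamma,\ |q'-q|<r .
\]
Then $\Hh^{k-1/2}(F)=0$.
\end{lemma}

\begin{proof}
Each $\Gamma$ contains a circular cone whose axis belongs to a fixed countable dense set of directions. Split $F$ into countably many pieces, according to this axis, the aperture, the constants and the size of $\varrho$. Cut each piece into subsets of small diameter. After a rotation we are reduced to the following situation. Points are written $(x,z)\in\R^{k-1}\times\R$. For some $K\ge1$ we have $F\subset[-K,K]^k$ and $|\varrho|\le K$, and for points of $F$
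\begin{equation}\label{e-cone}
z'-z>K|x'-x|\quad\Longrightarrow\quad\sqrt{z'-z}\le K\big(\varrho(x,z)-\varrho(x',z')\big).
\end{equation}

Let $F'\subset F$ be finite and nonempty, and fix $x\in\R^{k-1}$. For $q=(x_q,z_q)\in F'$ put $r_q=K|x_q-x|$. Go through $F'$ in order of nondecreasing $r_q$, and keep $q$ if $|z_q-z_p|>2r_q$ for every point $p$ kept earlier. Any two kept points satisfy
\[
|z_q-z_p|>r_p+r_q\ge K|x_q-x_p|.
\]
If $\zeta_1<\dots<\zeta_l$ are their heights, then \eqref{e-cone} gives
\[
\sum_i\sqrt{\zeta_{i+1}-\zeta_i}\le2K^2 .
\]
Moreover, every $q\in F'$ satisfies $|z_q-\zeta_i|\le2r_q$ for some $i$. Hence $\min_i|z-\zeta_i|\le3K\,\dist((x,z),F')$ for all $z$, and
\[
\int_{-2K}^{2K}\dist((x,z),F')^{-1/2}dz\le\sqrt{3K}\int_{-2K}^{2K}\big(\min_i|z-\zeta_i|\big)^{-1/2}dz\le C(K).
\]

Integrate in $x$, and let $F'$ increase to a dense subset of $F$. By monotone convergence, $\dist(\cdot,F)^{-1/2}$ is integrable on $[-2K,2K]^k$. It follows that the $\eps$-neighbourhood of $F$ has volume $o(\eps^{1/2})$. So $F$ can be covered by $o(\eps^{1/2-k})$ balls of radius $\eps$.
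\end{proof}

\section{The main result}\label{s-main}

\subsection{Statement}

\begin{theorem}\label{t-1}
Consider a smooth rank-varying sub-Riemannian structure on a manifold $M$ of dimension $n\ge3$. Assume that $n=3$, or that $\dim\Delta(q)\ge n-1$ for all $q$ outside a set of zero $\Hh^{n-3/2}$-measure. Then, for every $q_0\in M$,
\[
\Hh^{\,n-3/2}\big(\Am(q_0)\big)=0 .
\]
\end{theorem}

The theorem applies to every bracket generating distribution of corank one, with any metric. It also applies to generic almost-Riemannian structures, since by transversality their locus $\{\dim\Delta\le n-2\}$ has codimension at least four. We deduce it from the following statement, in which nothing is assumed about the structure.

\begin{theorem}\label{t-2}
For any smooth rank-varying sub-Riemannian structure, let $\mathcal F$ be the set of endpoints of the singular minimizers from $q_0$ whose Goh rank is at most one. Then $\Hh^{n-1/2}(\mathcal F)=0$, and $\Hh^{n-3/2}(\mathcal F\cap S)=0$ for every hypersurface $S$.
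\end{theorem}

\begin{corollary}\label{c-2}
If $\dim\Delta(q)\ge n-2$ for every $q$, then $\Hh^{n-1/2}(\Am(q_0))=0$ for every $q_0$.
\end{corollary}

Neither the exponent in Theorem~\ref{t-1} nor the restriction to minimizers can be improved.

\begin{theorem}\label{t-3}
For every $n\ge3$ there exist on $\R^n$ a smooth complete sub-Riemannian structure of constant rank $n-1$, and a smooth complete almost-Riemannian structure with $\dim\Delta\ge n-1$, each of which has the following properties at some point $q_0$.
\begin{itemize}
\item[(i)] The Hausdorff dimension of $\Am(q_0)$ is equal to $n-\frac32$.
\item[(ii)] The endpoints of the smooth embedded singular geodesics from $q_0$ cover a nonempty open subset of a hyperplane. For $n=3$ this plane is contained in the Martinet surface of the first structure and in the singular locus of the second.
\end{itemize}
\end{theorem}

\begin{remark}
We do not know whether the exponent $n-\frac12$ in Theorem~\ref{t-2} and Corollary~\ref{c-2} is optimal. Our method says nothing about minimizers of Goh rank two or more in arbitrary corank.
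\end{remark}

Theorems~\ref{t-1} and \ref{t-2} and Corollary~\ref{c-2} are proved in Section~\ref{ss-upper}. The proof of Theorem~\ref{t-3} occupies Sections~\ref{ss-constr}--\ref{ss-end}.

\subsection{Proof of the upper bounds}\label{ss-upper}

\begin{proof}[Proof of Theorem~\ref{t-2}]
By Proposition~\ref{p-normal} we may discard the endpoints of normal singular controls. Each remaining point $q$ is the endpoint of a strictly singular minimizer of Goh rank exactly one, by Proposition~\ref{p-std}(c). Let $\mu_q\in T_q^*M$ be the final value of a nonzero Goh lift. Lemma~\ref{l-drop} shows that, in any chart, these points satisfy the hypothesis of Lemma~\ref{l-meas} with $k=n$ and $\varrho=d(q_0,\cdot)$. This proves the first assertion.

For the second, work in a chart in which $S$ is a hyperplane. If $\mu_q$ annihilates $T_qS$, then $T_qS=\ker\mu_q\supset\Delta(q)$. Such points form a set of dimension at most $n-2$ by Lemma~\ref{l-char}. At any other point we apply Lemma~\ref{l-drop} with $e\in T_qS$. The cone $\Gamma$ then meets $T_qS$ in a nonempty open cone, and Lemma~\ref{l-meas} applies in $S$ with $k=n-1$.
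\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-1}]
By Proposition~\ref{p-normal} it suffices to consider the endpoints $q$ of strictly singular minimizers $u$. They satisfy $\Delta_2(q)\ne T_qM$, by Proposition~\ref{p-std}(c).

If $\dim\Delta(q)\ge n-1$, it follows that $q\in\Sigma$ and that $u$ has Goh rank one. By Lemma~\ref{l-sigma} and Theorem~\ref{t-2}, the set $\mathcal F\cap\Sigma$ has zero $\Hh^{n-3/2}$-measure. This proves the theorem under the second hypothesis.

If $n=3$, then $\Delta_2(q)\neq T_qM$ implies $q\in\Sigma$. So the endpoints of minimizers of Goh rank one lie again in $\mathcal F\cap\Sigma$. If the Goh rank is at least two, then $\dim\Delta=1$ all along $\gamma_u$, and Lemma~\ref{l-line} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-2}]
At the endpoint of a minimizer of Goh rank at least two we have $\dim\Delta_2\le n-2\le\dim\Delta$. Hence $\Am(q_0)\subset\mathcal F\cup\Sigma$, and $\Sigma$ has dimension at most $n-1$.
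\end{proof}

\subsection{Construction of the examples}\label{ss-constr}

We start in dimension three. The construction depends on a large integer $N$, and the index $j$ runs over the integers $j\ge N$. The letters $c,C$ denote positive constants independent of $N$, of $j$, and of the curves under consideration. The symbol $\asymp$ means equality up to such constants. We increase $N$ finitely many times without further notice. Set
\[
\delta_j=\frac{2^{-j}}{j},\qquad \eta_j=\frac{4^{-j}}{j^{30}} .
\]
These numbers satisfy
\begin{equation}\label{e-gaps}
\delta_j-\sum_{i>j}\delta_i\ge\frac{2^{-j}}{j(j+1)},\qquad \frac{\eta_j}{4}\le\sum_{i>j}\eta_i\le\frac{\eta_j}{3}.
\end{equation}

Let $I_j=(\frac1{j+1},\frac1j)$, with midpoint $m_j$ and half-length $\ell_j\asymp j^{-2}$. Let $I_j'$ and $I_j''$ be the closed intervals centred at $m_j$ with half-lengths $\frac9{10}\ell_j$ and $\frac45\ell_j$. Let $\chi(t)=\exp(-1/(1-t^2))$ for $|t|<1$, and $\chi(t)=0$ otherwise. For $|t|<1$,
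\begin{equation}\label{e-chi}
\chi''=(6t^4-2)\,|\log\chi|^4\chi .
\end{equation}
Define
\[
\phi_j(x)=a_j\,\chi\Big(\frac{x-m_j}{\ell_j}\Big),\qquad \tau_j(x)=t_j\,\chi\Big(\frac{2(x-m_j)}{\ell_j}\Big),
\]
where $a_j,t_j>0$ are determined by
\begin{equation}\label{e-norm}
\int\Big(\sqrt{1+\phi_j'^2}-1\Big)dx=\delta_j,\qquad \int\tau_j\phi_j^4\,dx=\eta_j .
\end{equation}
Since $\delta_j/\ell_j\to0$, we have
\begin{equation}\label{e-size}
a_j^2\asymp\delta_j\ell_j,\qquad a_j^4\ell_j\asymp4^{-j}j^{-8},\qquad t_j\asymp j^{-22},\qquad \tau_j\phi_j^4\le C\eta_j/\ell_j .
\end{equation}

Put $\phi=\sum\phi_j$ and $\tau=\sum\tau_j$ on $[-2,2]$, and extend both functions with period $4$. The $a_j$ decay exponentially, whereas $1/\ell_j$ grows polynomially. So $\phi$ and $\tau\phi$ are smooth, and $\|\phi\|_{C^2}$ and $\sup\tau$ tend to zero as $N\to\infty$.

By \eqref{e-chi}, $\phi''\ge0$ on $I_j\setminus I_j''$. On $I_j$ we have $|\log\phi|=|\log a_j|+|\log\chi|$ and $\ell_j^{-2}\le C|\log a_j|^4$. Hence $|\phi''|\le C\phi|\log\phi|^8$. It follows that, on the whole line,
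\begin{equation}\label{e-phi2}
|\phi''|\le\eps_N\,\phi^{1/3},\qquad |\phi''|\le Cj^8(\phi+2^{-j})\quad\text{for every }j\ge N,
\end{equation}
where $\eps_N\to0$ as $N\to\infty$.

Now define
\[
P=y\,(y-\phi(x)),\qquad A=P^2+\tau\phi\,(y-\phi)^2(2y+\phi),
\]
and
\[
X=\partial_x+A\,\partial_z,\qquad Y=\partial_y,\qquad W=P^2\partial_z .
\]
Our two structures have the orthonormal frames $(X,Y)$ and $(X,Y,W)$. Both are bracket generating, since $\partial_y^4A=24$. Both are complete, since their coefficients do not depend on $z$ and $|\dot x|,|\dot y|\le1$ along the solutions of \eqref{e-sys}. The second is almost-Riemannian, with singular locus $\{P=0\}$. We have
\[
\partial_yA=2P\,(2y-\phi+3\tau\phi).
\]
By Section~\ref{ss-martinet}, every curve tangent to $\mathrm{span}\{X,Y\}$ and contained in $\{P=0\}$ is singular for both structures.

On the sheet $y=0$ the function $A$ equals $\tau\phi^4$, and on the sheet $y=\phi$ it vanishes. More precisely,
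\begin{equation}\label{e-split}
A=P^2+\tau\phi^4\,\mathbf 1_{\{y<\phi/2\}}+R,\qquad |R|\le8\tau P^2 .
\end{equation}
Indeed, if $y<\phi/2$, then $R=\tau\phi\,y^2(2y-3\phi)$, with $\phi\le2|y-\phi|$ and $|2y-3\phi|\le4|y-\phi|$. If $y\ge\phi/2$, then $\phi(2y+\phi)\le8y^2$.

Let $q_0=(-1,0,0)$. To a sequence $\sigma=(\sigma_j)_{j\ge N}$ of zeros and ones we associate the smooth function $f_\sigma=\sum(1-\sigma_j)\phi_j$. Let $\gamma_\sigma$ be the curve from $q_0$, tangent to $\mathrm{span}\{X,Y\}$, which projects onto the graph of $f_\sigma$ over $[-1,1]$. It is smooth and singular. By \eqref{e-norm}, it has length $L_\sigma$ and ends at $(1,0,z_\sigma)$, where
\[
L_\sigma=2+\sum_j(1-\sigma_j)\delta_j,\qquad z_\sigma=\sum_j\sigma_j\eta_j .
\]

\subsection{Optimality of the curves $\gamma_\sigma$}\label{ss-opt}

\begin{proposition}\label{p-min}
If $N$ is large enough, then every $\gamma_\sigma$ is a length minimizer for both structures.
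\end{proposition}

\begin{proof}
It suffices to treat the frame $(X,Y,W)$, which has more admissible curves. Suppose that a solution of
\[
\dot x=u_1,\qquad\dot y=u_2,\qquad\dot z=Au_1+P^2u_3,\qquad u_1^2+u_2^2+u_3^2\le1,
\]
joins $q_0$ to $(1,0,z_\sigma)$ in time $L<L_\sigma$. Since $L<3$, we have $|x|,|y|\le\frac32$ along it. In particular it sees only one period of $\phi$. The plan is to attach to this competitor a sequence $\rho$, and to compare it with $\gamma_\rho$ in length and in height.

Integrals with respect to $ds$ are taken along the competitor, over $[0,L]$ or the indicated subset. Let $\Bb=\{s\mid u_1(s)<\frac9{10}\}$ and $T_j=\{s\mid x(s)\in I_j\}$. Define
\[
b=|\Bb|,\qquad b_j=|\Bb\cap T_j|,\qquad D=\int P^2ds,
\]
\[
D_j=\int_{T_j}P^2ds,\qquad e_j=\int_{T_j}(1-u_1)\,ds .
\]
Then
\begin{equation}\label{e-basic}
L-2=\int(1-u_1)\,ds,\qquad e_j\ge\frac{b_j}{10},\qquad\int_{T_j}u_2^2\,ds\le2e_j .
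\end{equation}

\medskip\noindent{\bf Step 1: the sequence $\rho$.}
We say that the index $j$ is
\begin{itemize}
\item of type I if $D_j\ge10\eta_j$;
\item of type II if $D_j<10\eta_j$ and $e_j\ge2\delta_j$;
\item of type III if $D_j<10\eta_j$ and $e_j<2\delta_j$.
\end{itemize}
We claim that, if $j$ is of type III, then $y-\phi(x)/2$ has a constant nonzero sign on the set of times at which $x\in I_j''$.

Let $s_-$ and $s_+$ be the first and the last such time. On $[s_-,s_+]$ we have $x\in I_j'$. Otherwise $x$ would cross a component of $I_j'\setminus I_j''$ from right to left, and this would give $e_j\ge\ell_j/10>2\delta_j$.

Suppose that $y=\phi(x)/2$ at some time $s_0\in[s_-,s_+]$. Then $\phi_0=\phi(x(s_0))\ge\chi(\frac9{10})a_j$. Let $0<\theta<\frac1{10}$ and $|s-s_0|\le\theta\ell_j$. Then $s\in T_j$, and by \eqref{e-size} and \eqref{e-basic},
\[
|\phi(x(s))-\phi_0|\le C\theta a_j,\qquad |y(s)-y(s_0)|\le(2\theta\ell_je_j)^{1/2}\le C\theta^{1/2}a_j .
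\]
If $\theta$ is a small enough constant, then $|P|\ge\phi_0^2/16$ at all these times. Hence
\[
D_j\ge c\,a_j^4\ell_j\ge c\,4^{-j}j^{-8}>10\eta_j ,
\]
a contradiction. The claim follows.

Set $\rho_j=1$ for type I and $\rho_j=0$ for type II. For type III, set $\rho_j=1$ if the sign in the claim is negative, and $\rho_j=0$ if it is positive. Finally, let
\[
\kappa=b+\sum_{j\text{ of type II}}\delta_j,\qquad w=y-\phi(x),\qquad G=\int_{\{y\ge\phi/2\}}|\phi''(x)|\,|w|\,ds .
\]
Where $y\ge\phi/2$ we have $|w|\le y$ and $\phi\le2y$, so that $w^2\le|P|$ and $\phi|w|\le2|P|$. There we obtain
\[
\phi^{1/3}|w|\le2|P|^{2/3},\qquad(\phi+2^{-j})|w|\le3|P|+4^{-j}.
\]
By \eqref{e-phi2} and H\"older's inequality,
\begin{equation}\label{e-G}
G\le C\eps_ND^{1/3},\qquad G\le Cj^8\big(D^{1/2}+4^{-j}\big)\quad\text{for every }j\ge N .
\end{equation}

\medskip\noindent{\bf Step 2: the length.}
We prove that
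\begin{equation}\label{e-length}
L\ge L_\rho+\frac{\kappa}{40}-G .
\end{equation}
If $\rho_j=1$, we use only $e_j\ge b_j/10$. If $j$ is of type II, then
\[
e_j=\tfrac34e_j+\tfrac14e_j\ge\delta_j+\frac{\delta_j+b_j}{40}.
\]
It remains to consider the indices of type III with $\rho_j=0$. Put $\omega=(1+\phi_j'^2)^{-1/2}$ and $v=\omega\phi_j'$. These are functions of $x$, and $\omega^2+v^2=1$. On $T_j$,
\[
1-u_1=(1-\omega u_1-vu_2)+\Big(\sqrt{1+\phi_j'^2}-1\Big)\dot x+v\,\dot w .
\]
The first term on the right is nonnegative. It is at least $\frac1{20}$ on $\Bb$, because $|v|\le\frac1{20}$. The last two terms vanish outside $T_j$, so we may integrate them over $[0,L]$. The second gives $\delta_j$. After an integration by parts, the third gives $-\int_{T_j}v'(x)\,u_1w\,ds$, where $v'=\omega^3\phi_j''$.

We bound $v'u_1w$ from above on $T_j$ in three cases.
\begin{itemize}
\item On $\Bb$ it is at most $\frac1{40}$, since $\|\phi\|_{C^2}$ is small.
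\item Outside $\Bb$, where $y\ge\phi/2$, it is at most $|\phi''||w|$.
\item Outside $\Bb$, where $y<\phi/2$, we have $x\notin I_j''$ by Step 1. So $v'\ge0$, $u_1>0$ and $w<0$, and the product is nonpositive.
\end{itemize}
Therefore
\[
e_j\ge\delta_j+\frac{b_j}{40}-\int_{T_j\cap\{y\ge\phi/2\}}|\phi''||w|\,ds .
\]
Outside $\bigcup T_j$ we use $1-u_1\ge\frac1{10}\mathbf 1_{\Bb}$. Adding all the contributions in \eqref{e-basic}, we obtain \eqref{e-length}.

\medskip\noindent{\bf Step 3: the height.}
We prove that
\begin{equation}\label{e-height}
z_\sigma-z_\rho\ge\frac D5-C\kappa^3 .
\end{equation}
By \eqref{e-split},
\[
z_\sigma=\int\big(P^2(u_1+u_3)+Ru_1\big)\,ds+\sum_j\Phi_j,\qquad\Phi_j=\int_{\{y<\phi/2\}}\tau_j\phi_j^4\,u_1\,ds .
\]
Outside $\Bb$ we have $u_1\ge0.9$ and $|u_3|\le0.44$. Since $\tau$ is small, the first integrand is at least $\frac25P^2$ there. On $\Bb$ it is at least $-2P^2$. Along the competitor, $P$ vanishes at $s=0$ and $|\dot P|\le C$. Hence
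\[
\max|P|^3\le3\int P^2|\dot P|\,ds\le CD .
\]
The first integral is therefore at least $\frac25D-CD^{2/3}b$.

If $j$ is of type III, then $\Phi_j=\rho_j\eta_j$. This follows from Step 1 and \eqref{e-norm}, because $\tau_j$ is supported in $I_j''$. For the other types, the integrand of $\Phi_j$ can be negative only on $\Bb\cap T_j$. So $\Phi_j\ge-Cb_j\eta_j/\ell_j$, by \eqref{e-size}. Now
\[
\frac{\eta_j}{\ell_j}\le C\eta_j^{2/3}\le CD^{2/3}\quad\text{for type I},\qquad
\frac{\eta_j}{\ell_j}\le C\delta_j^2\le C\kappa^2\quad\text{for type II}.
\]
Moreover, the sum of the $\eta_j$ of type I is at most $D/10$. Hence
\[
\sum_j\Phi_j\ge z_\rho-\frac D{10}-C(D^{2/3}+\kappa^2)\,b .
\]
Since $b\le\kappa$, we get $z_\sigma-z_\rho\ge\frac3{10}D-CD^{2/3}\kappa-C\kappa^3$. Young's inequality gives \eqref{e-height}.

\medskip\noindent{\bf Step 4: conclusion.}
From \eqref{e-length} and $L<L_\sigma$ we deduce $\kappa\le40(G+|L_\sigma-L_\rho|)$. By the first bound in \eqref{e-G},
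\[
\kappa^3\le C\eps_N^3D+C|L_\sigma-L_\rho|^3 .
\]
For $N$ large, \eqref{e-height} becomes
\begin{equation}\label{e-key}
z_\sigma-z_\rho\ge\frac D{10}-C|L_\sigma-L_\rho|^3 .
\end{equation}

If $\rho=\sigma$, then $D=0$. Hence $G=0$, and \eqref{e-length} gives $L\ge L_\sigma$, a contradiction.

Otherwise, let $j$ be the first index at which $\rho$ and $\sigma$ differ. Then $|L_\sigma-L_\rho|\le2\delta_j$. Since $\delta_j^3/\eta_j\to0$, inequality \eqref{e-key} implies
\[
z_\sigma-z_\rho\ge\frac D{10}-\frac{\eta_j}3 .
\]
If $\rho_j=1$ and $\sigma_j=0$, then $z_\sigma-z_\rho\le-\frac23\eta_j$ by \eqref{e-gaps}, which is impossible. So $\rho_j=0$ and $\sigma_j=1$. Then $z_\sigma-z_\rho\le\frac43\eta_j$, whence $D\le17\eta_j$. The second bound in \eqref{e-G} and \eqref{e-gaps} now give
\[
G\le C\big(2^{-j}j^{-7}+4^{-j}j^8\big)<\frac{2^{-j}}{j(j+1)}\le L_\rho-L_\sigma .
\]
By \eqref{e-length}, $L\ge L_\rho-G>L_\sigma$. This contradiction proves the proposition.
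\end{proof}

\subsection{Proof of Theorem \ref{t-3}}\label{ss-end}

Fix $N$ as in Proposition~\ref{p-min}, and let $\mathcal C$ be the set of all the heights $z_\sigma$. Initial arcs of $\gamma_\sigma$ are singular minimizers. Hence, for $n=3$ and for both structures,
\[
\Am(q_0)\supset[\tfrac12,1]\times\{0\}\times\mathcal C .
\]
Let $\nu$ be the image on $\mathcal C$ of the uniform product measure on sequences. By \eqref{e-gaps}, two sequences which differ at some index at most $j$ have heights at least $\frac23\eta_j$ apart. So an interval of length less than $\frac23\eta_j$ has $\nu$-measure at most $2^{N-j}$. Consequently, for every $\alpha<\frac12$ there is $C_\alpha$ such that $\nu(I)\le C_\alpha|I|^\alpha$ for all intervals $I$. The mass distribution principle, applied to the product of $\nu$ with Lebesgue measure, shows that $\Am(q_0)$ has dimension at least $\frac32$. By Theorem~\ref{t-1} equality holds. This proves (i) for $n=3$.

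For (ii), note that both structures are invariant under $x\mapsto x+4$ and under translations in $z$. Choose four sequences $\sigma^0,\dots,\sigma^3$. Let $f$ be equal to $f_{\sigma^i}(x-4i)$ on $[4i-2,4i+2]$, for $i=0,\dots,3$. Lift the graph of $f$ starting from $q_0$, and stop at some abscissa $x\in(13,14)$. We obtain a smooth embedded singular curve.

Each of its points has a neighbourhood in the curve which is either an arc of a translate of some $\gamma_{\sigma^i}$, or a straight segment with $\dot x=1$. Both are minimizing, so the curve is a geodesic. Its endpoint is $(x,0,\sum k_j\eta_j)$, where the digits $k_j=\sigma_j^0+\dots+\sigma^3_j$ can be chosen arbitrarily in $\{0,\dots,4\}$. By \eqref{e-gaps} we have $\eta_j\le4\sum_{i>j}\eta_i$ for all $j$. The greedy algorithm then represents every number in $[0,4\sum\eta_j]$ as such a sum. So the endpoints cover an open rectangle in the plane $\{y=0\}$, on which $P$ and $\partial_yA$ vanish. This proves (ii) for $n=3$.

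For $n>3$, take the product with the Euclidean space $\R^{n-3}$. Pair a singular minimizer, or a singular geodesic, with a segment, both run at constant speed. The result is a singular minimizer, or a singular geodesic, of the product. The two sets of endpoints found above are thus multiplied by $\R^{n-3}$, and the same argument gives (i) and (ii). \qed

\end{document}
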